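\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bY}{\overline Y}
\newcommand{\el}{\mathrm{el}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Concave caps and the ECH Weyl law]{Concave caps and the remainder in the Weyl law for embedded contact homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Weyl law for the spectral invariants of embedded contact homology holds with bounded remainder. This is true for every contact form on every closed connected three-manifold and for all homogeneous classes. The order of the remainder is optimal. The general estimate available so far was $O(k^{2/5})$, and boundedness was known for domains in $\R^4$. As applications we obtain sharp Weyl laws for the ECH capacities of Liouville domains and for Hutchings' elementary spectral invariants. The proof caps the contact manifold by an exact cobordism to the round sphere, which is allowed a second concave end.
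\end{abstract}

\maketitle
\tableofcontents

\section{Basic definitions and main results}

We first fix the terminology in which the result is stated.
\smallskip\\
{\bf Contact forms.}
All $3$-manifolds are closed and oriented, and $\bY$ is $Y$ with the opposite orientation. Contact forms are smooth and satisfy $\lambda\wedge d\lambda>0$; they may be degenerate. We put $\vol(Y,\lambda)=\int_Y\lambda\wedge d\lambda$. The boundary of the ball $B(a)=\{\pi|z|^2\le a\}\subset\C^2$, with its standard contact form, is called a \emph{round sphere}. Its volume is $a^2$.
\smallskip\\
{\bf Directed cobordisms.}
A \emph{cobordism from $Y_-$ to $Y_+$} is a compact oriented $4$-manifold $X$ with $\partial X=Y_+\sqcup\bY_-$. We call it \emph{directed} from $(Y_-,\lambda_-)$ to $(Y_+,\lambda_+)$ if it is equipped with a $1$-form $\theta$ such that $d\theta\wedge d\theta>0$ and $\theta|_{Y_\pm}=\lambda_\pm$. Thus directed cobordisms are exact, with concave end $Y_-$ and convex end $Y_+$. By Stokes' theorem,
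\[
v(X):=\int_Xd\theta\wedge d\theta=\vol(Y_+,\lambda_+)-\vol(Y_-,\lambda_-).
\]
{\bf Embedded contact homology.}
Coefficients are in $\F=\Z/2$. For non-degenerate $\lambda$, embedded contact homology (ECH) is the homology of a complex generated by certain Reeb links with multiplicities. The complex is filtered by the action, that is, by the total period. Taubes \cite{Ta} identified ECH with the monopole Floer cohomology
\[
\cH(Y)=\bigoplus_{\fs}\cH(Y,\fs),\qquad \cH(Y,\fs)=\widehat{HM}{}^{-*}(Y,\fs;\F),
\]
of Kronheimer and Mrowka \cite{KM}. Links in the class $\Gamma\in H_1(Y)$ correspond to a spin$^c$ structure $\fs$ with $c_1(\fs)=c_1(\ker\lambda)+2\,\mathrm{PD}(\Gamma)$. If this class is torsion, we call $\fs$ \emph{torsion}. In that case $\cH(Y,\fs)$ has a relative $\Z$-grading. We fix a lift to an absolute grading and write $\cH_k(Y,\fs)$ for the part of degree $k$.
\smallskip\\
{\bf Spectral invariants.}
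For $0\ne\sigma\in\cH(Y)$ and non-degenerate $\lambda$, let $c_\sigma(\lambda)$ be the least $L$ such that $\sigma$ is represented by a sum of generators of action at most $L$. The function $f\mapsto c_\sigma(e^f\lambda)$ is $C^0$-continuous, and this defines $c_\sigma$ for all contact forms \cite{Hq,CHR}.

\begin{thm}\label{main}
Let $\lambda$ be a contact form on a closed connected $3$-manifold $Y$, and let $\fs$ be a torsion spin$^c$ structure. There is a constant $C$ such that
\[
\Big|\,c_\sigma(\lambda)-\sqrt{k\,\vol(Y,\lambda)}\,\Big|\le C
\]
for all $k\ge0$ and all non-zero $\sigma\in\cH_k(Y,\fs)$.
\end{thm}

\begin{rem}
The order of the remainder cannot be improved. On $\partial B(a)$ it has lower limit $-3a/2$ and upper limit $-a/2$, by (S4) below. The theorem does not address Hutchings' conjecture \cite{Hr} that the remainder converges for generic star-shaped domains.
\end{rem}

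The leading term is the volume property of Cristofaro-Gardiner, Hutchings and Ramos \cite{CHR}, whose remainder is $o(k^{1/2})$. Sun \cite{Su} improved this to $O(k^{125/252})$. Cristofaro-Gardiner and Savale \cite{CS} obtained $O(k^{2/5})$ and left the optimal exponent open. To our knowledge theirs is the best published estimate valid for all contact $3$-manifolds. These proofs estimate solutions of the Seiberg--Witten equations on $Y$.

More is known for the ECH capacities of smooth domains in $\R^4$. Hutchings \cite{Hr} proved the bound $O(k^{1/4})$, and Edtmair \cite{Ed} proved the bound $O(1)$. In that setting a lower estimate comes from packing the domain with balls. An upper estimate comes from packing its complement in a large ball. A general contact manifold has no such complement, and our task is to provide a substitute.
\smallskip\\
We take the strategy from Zehmisch's work on the Weinstein conjecture \cite{Ze}. There the contact manifold is capped off so that it lies in a $4$-manifold whose Seiberg--Witten theory is understood, and directed cobordisms are inserted to reach every contact form. The caps in \cite{Ze} are made to have large $b_2^+$. Here we need the opposite, since a cobordism with $b_2^+>0$ induces the zero map in high degrees. We keep $b_2^+=0$ by allowing a second concave end $Y'$, and we arrive at the round sphere (Proposition \ref{cap}). Symplectic manifolds with two concave ends go back to Gay \cite{Ga}. The cobordism map then pairs $\cH(Y)$ with $\cH(Y')$. This pairing turns the \emph{lower} estimate for $Y'$ into the \emph{upper} estimate for $Y$.

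Two geometric results enter the proof. The first is packing stability \cite{Ed}.

\begin{thm}[Edtmair]\label{pack}
Let $(X,\omega)$ be a compact connected symplectic $4$-manifold with smooth boundary. For every sufficiently large $N$, and every $a$ with $Na^2<\int_X\omega\wedge\omega$, the disjoint union of $N$ copies of $B(a)$ embeds symplectically into the interior of $X$.
\end{thm}

The second is the four-dimensional case of \cite[Theorem 1.1]{EM}, in which both ends have to be overtwisted.

\begin{thm}[Eliashberg, Murphy]\label{flex}
Let $X$ be a connected cobordism between non-empty connected overtwisted contact $3$-manifolds $(Y_-,\xi_-)$ and $(Y_+,\xi_+)$. Suppose that $X$ has an almost complex structure, compatible with the orientation, whose complex tangencies along $Y_\pm$ are the oriented plane fields $\xi_\pm$. Then $X$ can be made a directed cobordism between contact forms for $\xi_-$ and $\xi_+$.
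\end{thm}

Section \ref{appl} contains two applications. Section \ref{back} lists the Floer-theoretic facts that we quote. The lower estimate is proved in Section \ref{low}. The pairing is constructed smoothly in Section \ref{two}, and it is realised by a directed cobordism in Section \ref{real}, where the proof is completed.

\section{Application to capacities and elementary invariants}\label{appl}

For connected $Y$ the group $\cH(Y)$ carries an endomorphism $U$ of degree $-2$. Let $(W,\omega)$ be a $4$-dimensional Liouville domain with connected boundary $(Y,\lambda)$. The empty link defines a non-zero class $[\emptyset]\in\cH(Y)$. The $k$-th \emph{ECH capacity} \cite{Hq} is
\[
c_k(W)=\inf\{c_\sigma(\lambda)\mid U^k\sigma=[\emptyset]\}.
\]
It can be infinite \cite{Be}.

\begin{cor}
If all ECH capacities of $W$ are finite, then
\[
c_k(W)=\sqrt{2k\textstyle\int_W\omega\wedge\omega}+O(1).
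\]
\end{cor}

\begin{proof}
The hypothesis implies that $U$ is not nilpotent on the summand containing $[\emptyset]$. By (H1) below, that summand belongs to a torsion spin$^c$ structure. Passing to a homogeneous component does not increase $c_\sigma$, so the infimum may be taken over classes of degree $\deg[\emptyset]+2k$. Now apply Theorem \ref{main}.
\end{proof}

In \cite{He} Hutchings defined \emph{elementary spectral invariants} $c_k^{\el}(\lambda)\ge0$ by a max-min over holomorphic curves through $k$ points; see also the survey \cite{Hs}. They scale linearly with $\lambda$. We quote two further properties from \cite[Sections 4 and 6]{He}, for connected $Y$.
\begin{enumerate}
\item[(E1)] If $U^k\sigma\ne0$, then $c^{\el}_k(\lambda)\le c_\sigma(\lambda)$.
\item[(E2)] Suppose that $N$ disjoint copies of $B(a)$ embed symplectically between $\lambda/2$ and $\lambda$ in the symplectisation. Then
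\[
c^{\el}_{k+n_1+\dots+n_N}(\lambda)\ge c_k^{\el}(\lambda/2)+\sum_i c_{n_i}(B(a)).
\]
\end{enumerate}

\begin{cor}
For every contact form on a closed connected $3$-manifold,
\[
c^{\el}_k(\lambda)=\sqrt{2k\,\vol(Y,\lambda)}+O(1).
\]
\end{cor}

\begin{proof}
By (H1) there are a torsion $\fs$ and classes $\sigma_k\in\cH_{k_0+2k}(Y,\fs)$ with $U^k\sigma_k\ne0$. So (E1) and Theorem \ref{main} give the upper estimate. For the lower one, put $m(2k)=c_k^{\el}(\lambda)$ and $m(2k+1)=\infty$. By (E2), Theorem \ref{pack} and inequality \eqref{balls} below, $m$ satisfies the hypothesis of Lemma \ref{rec} with $V=\vol(Y,\lambda)$.
\end{proof}

\section{Cobordism maps and spectral invariants}\label{back}

For a disconnected manifold, $\cH$ is the tensor product of the groups of the components, and $\cH(\emptyset)=\F$. Each component has its own map $U$. In all our cobordisms, every component meets $Y_+$ in exactly one connected $3$-manifold.

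Properties (H1)--(H3) are from \cite{KM}. For disconnected ends see \cite{HT,Bl}, and compare \cite[Sections 2 and 3]{CHR}.

\begin{enumerate}
\item[(H1)] Let $Y$ be connected. Every element of $\cH(Y)$ is killed by a power of $U$. The non-torsion summands together have finite dimension. For torsion $\fs$, the groups $\cH_k(Y,\fs)$ are finite-dimensional, vanish for $k\ll0$, and are non-zero for infinitely many $k$. The map $U:\cH_{k+2}(Y,\fs)\to\cH_k(Y,\fs)$ is bijective for $k\gg0$. The group $\cH(S^3)$ has a basis $\zeta_0,\zeta_1,\dots$ with $\deg\zeta_n=2n$, $U\zeta_{n+1}=\zeta_n$ and $U\zeta_0=0$.

\item[(H2)] A cobordism $X$ from $Y_-$ to $Y_+$ induces a map $\Phi_X:\cH(Y_+)\to\cH(Y_-)$, which depends only on the smooth cobordism. Products induce the identity, gluing corresponds to composition, and disjoint union corresponds to the tensor product. If $X$ is connected, then $\Phi_XU=U\Phi_X$, where the second $U$ may be that of any component of $Y_-$. The ball gives $\Phi_{B^4}(\zeta_0)=1$ and $\Phi_{B^4}(\zeta_n)=0$ for $n>0$.

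\item[(H3)] One has $\Phi_X=\sum_\ft\Phi_{X,\ft}$, summed over the spin$^c$ structures on $X$, and the summands commute with $U$ as in (H2). If $\ft$ is torsion on $\partial X$, then $\Phi_{X,\ft}$ is homogeneous. If $\ft$ and $\ft'$ have the same torsion restrictions, the degrees of their maps differ by $\frac14|c_1(\ft)^2-c_1(\ft')^2|$. If $Y_\pm$ are connected rational homology spheres and $b_1(X)=b_2^+(X)=0$, then each $\Phi_{X,\ft}$ is an isomorphism in all large degrees \cite[Proposition 39.1.2]{KM}.
\end{enumerate}

We also use the connected sum theorem of Bloom, Mrowka and Ozsv\'ath. Published proofs are in \cite[Section 6]{KLT} and \cite{Li}.

\begin{enumerate}
\item[(H4)] Let $Y_1,Y_2$ be connected, and let $H$ be the cobordism from $Y_1\sqcup Y_2$ to $Y_1\#Y_2$ given by one $1$-handle. With $A=\cH(Y_1)\otimes\cH(Y_2)$ there is an exact sequence
\[
A\xrightarrow{\ U\otimes1+1\otimes U\ }A\longrightarrow\cH(Y_1\#Y_2)\xrightarrow{\ \Phi_H\ }A.
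\]
\end{enumerate}

The spectral invariants have the following properties \cite{Hq,HT,CHR}. They extend from non-degenerate forms to all forms by continuity. We set $c_0=-\infty$ for the zero class.

\begin{enumerate}
\item[(S1)] For $\sigma\ne0$ and $r>0$ we have $c_\sigma\ge0$ and $c_\sigma(r\lambda)=rc_\sigma(\lambda)$. Moreover $c_{\sigma+\tau}\le\max(c_\sigma,c_\tau)$. The projection of $\cH(Y)$ onto a summand $\cH_k(Y,\fs)$ does not increase $c$.
\item[(S2)] If $X$ is directed, then $c_{\Phi_X\tau}(\lambda_-)\le c_\tau(\lambda_+)$.
\item[(S3)] On a disjoint union $Y_1\sqcup Y_2$, the number $c_t$ is the minimum of $\max_i(c_{a_i}+c_{b_i})$ over all expressions $t=\sum_ia_i\otimes b_i$. This is the K\"unneth formula for filtered complexes over a field.
\item[(S4)] On $\partial B(a)$ we have $c_{\zeta_n}=c_n(B(a))=da$, where $d\ge0$ is the integer with $d^2+d\le2n\le d^2+3d$. In particular,
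\[
a\big(\sqrt{2n}-\tfrac32\big)\le c_{\zeta_n}\le a\sqrt{2n}.
\]
\end{enumerate}

A \emph{slice} of a tensor $t\in A\otimes B$ is an element $(1\otimes g)t\in A$, where $g:B\to\F$ is linear. The slices of $t$ form a subspace of $A$.

\begin{lem}\label{slice}
Let $t\in\cH(Y_1)\otimes\cH(Y_2)$, and let $g:\cH(Y_2)\to\F$ factor through the projection onto $\cH_j(Y_2,\fs)$. If $c_y\ge b$ for all non-zero $y\in\cH_j(Y_2,\fs)$, then $c_{(1\otimes g)t}\le c_t-b$.
\end{lem}

\begin{proof}
Choose an optimal expression $t=\sum a_i\otimes b_i$ as in (S3). If $g(b_i)\neq0$, then $c_{b_i}\ge b$ by (S1), and so $c_{a_i}\le c_t-b$. The slice is the sum of these $a_i$.
\end{proof}

The next formula, with its proof, follows \cite[Section 3]{CHR}.

\begin{lem}\label{punct}
Let $X$ be connected, and let $X^\circ$ be obtained by removing $N$ open balls from its interior. Regard the new spheres as part of $Y_-$. Then
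\[
\Phi_{X^\circ}(\tau)=\sum_{n_1,\dots,n_N\ge0}\Phi_X(U^{n_1+\dots+n_N}\tau)\otimes\zeta_{n_1}\otimes\dots\otimes\zeta_{n_N}.
\]
\end{lem}

\begin{proof}
The coefficient of $\zeta_{n_1}\otimes\dots\otimes\zeta_{n_N}$ is extracted by applying $\Phi_{B^4}U^{n_i}$ to the $i$-th sphere, for each $i$. By (H2) the powers of $U$ can be moved to $Y_+$. The balls then fill $X^\circ$ up to $X$.
\end{proof}

\section{Packing a directed cobordism}\label{low}

\begin{prop}\label{gain}
Let $X$ be a connected directed cobordism from $(Y_-,\lambda_-)$ to a connected $(Y_+,\lambda_+)$, and put $v=v(X)$. There is a constant $C$ such that for all $\tau\in\cH(Y_+)$ and all integers $l\ge0$,
\[
c_{\Phi_X(U^l\tau)}(\lambda_-)+\sqrt{2lv}\le c_\tau(\lambda_+)+C.
\]
\end{prop}

\begin{proof}
Fix $N$ as in Theorem \ref{pack}, and let $Na^2<v$. Remove the interiors of $N$ disjoint symplectic copies of $B(a)$. On each ball, $\theta$ differs from the standard primitive by an exact form. After adding the differential of a function supported near the balls, we may therefore regard $X^\circ$ as a directed cobordism whose new ends are round spheres.

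Write $l=n_1+\dots+n_N$ with integers $n_i\ge0$ satisfying $n_i\ge l/N-1$. By (S2), Lemma \ref{punct}, and Lemma \ref{slice} applied to each sphere,
\[
c_{\Phi_X(U^l\tau)}(\lambda_-)+\sum_ic_{n_i}(B(a))\le c_\tau(\lambda_+).
\]
Since $\sqrt{2n_i}\ge\sqrt{2l/N}-\sqrt2$, property (S4) gives
\begin{equation}\label{balls}
\sum_ic_{n_i}(B(a))\ge\sqrt{2l\,Na^2}-3Na.
\end{equation}
Let $Na^2$ tend to $v$. The claim follows with $C=3\sqrt{Nv}$.
\end{proof}

The negative half of a symplectisation is self-similar. The errors produced by its successive layers therefore form a geometric series, which the next lemma sums.

\begin{lem}\label{rec}
Let $V>0$ and $C\ge0$. Suppose that $m:\Z_{\ge0}\to[0,\infty]$ satisfies
\[
m(k)\ge\tfrac12\,m(k-2l)+\sqrt{2l\cdot\tfrac34V}-C\qquad\text{whenever }0\le2l\le k.
\]
Then $m(k)\ge\sqrt{kV}-C'$ for all $k$, where $C'=2C+\sqrt{6V}$.
\end{lem}

\begin{proof}
The claim is trivial for $k\le2$. For $k\ge3$ take $l=\lfloor3k/8\rfloor\ge1$. Then $k-2l\ge k/4$ and $2l\ge3k/4-2$. By induction,
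\[
m(k)\ge\Big(\tfrac14\sqrt{kV}-\tfrac12C'\Big)+\Big(\tfrac34\sqrt{kV}-\sqrt{3V/2}\Big)-C=\sqrt{kV}-C'.\qedhere
\]
\end{proof}

\begin{prop}\label{lower}
In the situation of Theorem \ref{main} there is a constant $C$ such that $c_\sigma(\lambda)\ge\sqrt{k\vol(Y,\lambda)}-C$ for all $k\ge0$ and all non-zero $\sigma\in\cH_k(Y,\fs)$.
\end{prop}

\begin{proof}
Shifting the grading only affects the constant. We may thus assume that $U:\cH_{k+2}(Y,\fs)\to\cH_k(Y,\fs)$ is bijective for all $k\ge0$. Let $m(k)$ be the minimum of $c_\sigma(\lambda)$ over the non-zero classes of degree $k$, with $m(k)=\infty$ if there are none. Put $V=\vol(Y,\lambda)$.

The product $X=[\frac12,1]\times Y$ with $\theta=r\lambda$ is directed from $\lambda/2$ to $\lambda$. It has $v(X)=\frac34V$ and $\Phi_X=\mathrm{id}$. Proposition \ref{gain} and (S1) now give the hypothesis of Lemma \ref{rec}.
\end{proof}

\section{A cobordism with two incoming ends}\label{two}

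This section involves no contact geometry. Let $Y$ and $M$ be connected $3$-manifolds. Take $Y\times[0,1]$ and $M\times[2,3]$, and join $Y\times\{1\}$ to $M\times\{2\}$ by a $1$-handle. The result is a cobordism
\[
Z(M)\quad\text{from}\quad Y\sqcup(\bY\#M)\quad\text{to}\quad M,
\]
where $Y=Y\times\{0\}$ and the outgoing end is $M\times\{3\}$. We show that the slices of $\Phi_{Z(M)}$ exhaust $\cH(Y)$ in large degrees. The argument is a version of the zigzag identity of topological field theory; compare \cite{Zk} for Heegaard Floer homology.

\begin{prop}\label{dual}
Let $x_0,x_1,\ldots\in\cH(M)$ be classes, not all zero, with $Ux_{n+1}=x_n$ and $Ux_0=0$. There is an integer $p$ such that every $\sigma\in U^p\cH(Y)$ is a slice of $\Phi_{Z(M)}(x_n)$ for all sufficiently large $n$.
\end{prop}

\begin{lem}\label{kernel}
In (H4), the kernel of $\Phi_H$ is annihilated by a power of $U$.
\end{lem}

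\begin{proof}
By (H1), for $i=1,2$ and large $q$, the subspace $D_i=U^q\cH(Y_i)$ has finite codimension and satisfies $UD_i=D_i$. Choose a linear right inverse $R$ of $U$ on $D_1$. For $a\in D_1$ and $b\in\cH(Y_2)$ we have
\[
(U\otimes1+1\otimes U)\sum_{i\ge0}R^{i+1}a\otimes U^ib=a\otimes b,
\]
and the sum is finite. So the image of $U\otimes1+1\otimes U$ contains $D_1\otimes\cH(Y_2)$. By symmetry it also contains $\cH(Y_1)\otimes D_2$. Its cokernel is therefore finite-dimensional, and by (H4) so is $\ker\Phi_H$. Each element of this kernel is killed by a power of $U$, and the claim follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{dual}]
Let $T$ be $Y\times[0,1]$ with an open ball removed, regarded as a cobordism from $Y\sqcup\bY$ to $S^3$. Let $H(M)$ be the $1$-handle cobordism from $\bY\sqcup M$ to $\bY\#M$.

Glue $H(M)$ to the end $\bY\#M$ of $Z(M)$. The two $1$-handles $[0,1]\times B^3$ are glued along $[0,1]\times S^2$ and form a tube $[0,1]\times S^3$. The result is the interior connected sum of $Y\times[0,1]$ and $M\times[2,3]$. This is also obtained by removing a ball from $M\times[2,3]$ and gluing $T$ to the new sphere. Hence (H2) and Lemma \ref{punct} give
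\begin{equation}\label{split}
(1\otimes\Phi_{H(M)})\,\Phi_{Z(M)}(x)=\sum_{i\ge0}\Phi_T(\zeta_i)\otimes U^ix
\qquad\text{for all }x\in\cH(M).
\end{equation}

We first use \eqref{split} with $Y$ in place of $M$. The cobordism $Z(Y)$ is the complement in $Y\times[0,3]$ of the interior of $K=(Y\setminus\mathring B^3)\times[1,2]$. Filling $K$ back in gives a product. So the functional $\Phi_K:\cH(\bY\#Y)\to\F$ satisfies
\[
(1\otimes\Phi_K)\Phi_{Z(Y)}=\mathrm{id}.
\]
By Lemma \ref{kernel}, choose $p$ with $U^p\ker\Phi_{H(Y)}=0$. Then $\Phi_KU^p$ vanishes on $\ker\Phi_{H(Y)}$. Thus $\Phi_KU^p=g\,\Phi_{H(Y)}$ for some functional $g$ on $\cH(\bY)\otimes\cH(Y)$. For $\sigma=U^p\rho$ we obtain
\begin{align*}
\sigma&=(1\otimes\Phi_K)\Phi_{Z(Y)}(U^p\rho)=(1\otimes\Phi_KU^p)\Phi_{Z(Y)}(\rho)\\
&=(1\otimes g)\sum_{i=0}^r\Phi_T(\zeta_i)\otimes U^i\rho
=\sum_{i=0}^r(1\otimes g_i)\Phi_T(\zeta_i).
\end{align*}
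Here $r$ is chosen with $U^{r+1}\rho=0$, and $g_i=g(\,\cdot\otimes U^i\rho)$.

Now return to $M$. The non-zero $x_n$ are linearly independent, as one sees by applying powers of $U$. Let $n\ge r$ be so large that $x_{n-r}\ne0$. Then there are functionals $h_0,\dots,h_r$ on $\cH(M)$ with $h_i(U^{i'}x_n)=\delta_{ii'}$ for all $i'\ge0$. By \eqref{split}, the slice of $\Phi_{Z(M)}(x_n)$ along the functional $\big(\sum_ig_i\otimes h_i\big)\Phi_{H(M)}$ equals $\sigma$.
\end{proof}

\section{Realisation and proof of the main theorem}\label{real}

Suppose that $\lambda_1$ and $\lambda_2$ define the same co-oriented contact structure, and that $R$ is large. Then the part of the symplectisation between $\lambda_1$ and $R\lambda_2$ is a directed cobordism diffeomorphic to a product. As in \cite[Section 5]{Ze}, we may therefore glue directed cobordisms along contactomorphic ends after rescaling the upper one. In the same way we may prescribe the form on the concave end, and prescribe the form on the convex end up to a constant factor.

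We first place one overtwisted manifold below the sphere.

\begin{lem}\label{ot}
There are an overtwisted rational homology sphere $(M,\xi_M)$, a directed cobordism $X_0$ from $M$ to a round sphere, and a spin$^c$ structure $\ft_1$ on $X_0$ with the following properties.
\begin{enumerate}
\item The classes $x_n=\Phi_{X_0,\ft_1}(\zeta_n)$ are not all zero.
\item If $\ft\neq\ft_1$ has the same restriction to $M$ as $\ft_1$, then $\Phi_{X_0,\ft}$ and $\Phi_{X_0,\ft_1}$ have different degrees.
\end{enumerate}
\end{lem}

\begin{proof}
Take a Legendrian $(2,5)$-torus knot in the standard sphere with Thurston--Bennequin invariant $3$, and stabilise it once. Contact $(+1)$-surgery on a stabilised knot is overtwisted \cite{Oz}. Let $(M,\xi_M)$ be the result; its smooth surgery coefficient is $3$.

The surgery is undone by a Legendrian surgery on the dual knot \cite{DG}. The corresponding Weinstein handle gives $X_0$. Smoothly, $X_0$ is the trace of the $3$-surgery with its orientation reversed. So $H_1(X_0)=0$ and the intersection form is $(-3)$.

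The spin$^c$ structures $\ft_\nu$ on $X_0$ are indexed by the odd integers $\nu$, the values of $c_1$ on a generator of $H_2(X_0)$. We have $c_1(\ft_\nu)^2=-\nu^2/3$. Two of them agree on $M$ exactly when their indices are congruent modulo $6$. The only $\nu\equiv1\pmod 6$ with $\nu^2=1$ is $\nu=1$. Both claims now follow from (H3).
\end{proof}

Fix $(Y,\lambda)$ and $\fs$ as in Theorem \ref{main}. Let $\pi_k$ denote the projection of $\cH(Y)$ onto $\cH_k(Y,\fs)$.

\begin{prop}\label{cap}
There are a connected contact manifold $(Y',\lambda')$ with a torsion spin$^c$ structure $\fs'$, a connected directed cobordism $X$ from $(Y,\lambda)\sqcup(Y',\lambda')$ to a round sphere, and integers $k_0,j_0,\kappa$ with the following property. Suppose that
\[
k\ge k_0,\qquad n\ge0,\qquad j:=2n+\kappa-k\ge j_0.
\]
Then every $\sigma\in\cH_k(Y,\fs)$ can be written as
\[
\sigma=(\pi_k\otimes g)\,\Phi_X(\zeta_n),
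\]
where $g:\cH(Y')\to\F$ factors through the projection onto $\cH_j(Y',\fs')$.
\end{prop}

\begin{proof}
Take $M$, $X_0$ and $x_n$ from Lemma \ref{ot}. Put $Z=Z(M)$ and $Y'=\bY\#M$.
\smallskip\\
\emph{The symplectic structure.}
On $Y\times[0,1]$ and $M\times[2,3]$ choose almost complex structures coming from the symplectisations of $\ker\lambda$ and $\xi_M$. The space $SO(4)/U(2)=S^2$ is connected, so they extend over the $1$-handle to an almost complex structure $J$ on $Z$. The complex tangencies along $Y'$ form an oriented plane field. By \cite{El} it is homotopic to an overtwisted contact structure $\xi'$. After a homotopy of $J$ near $Y'$ we may assume that it equals $\xi'$. Choose a contact form $\lambda'$ for $\xi'$.

Join $Y$ to $Y'$ by an embedded arc in $Z$. A regular neighbourhood $Z_1$ of the union of $Y$, $Y'$ and the arc is the $1$-handle cobordism from $Y\sqcup Y'$ to $Y\#Y'$. Give it the directed structure of a Weinstein handle attachment \cite{We}. Since $S^2$ is simply connected, $J$ can be homotoped, relative to $\partial Z$, to be compatible with this structure on $Z_1$.

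The rest of $Z$ is a connected almost complex cobordism from the contact connected sum $Y\#Y'$ to $(M,\xi_M)$. Both ends are connected and overtwisted, so Theorem \ref{flex} makes it directed. Gluing $Z_1$, this cobordism and $X_0$, we obtain a directed cobordism $X$ with concave end $(Y,\lambda)\sqcup(Y',\lambda')$ and with a round sphere as convex end. By (H2), $\Phi_X=\Phi_Z\Phi_{X_0}$.
\smallskip\\
\emph{The induced map.}
A spin$^c$ structure on $Z$ is the same as a pair of spin$^c$ structures on $Y$ and on $M$. Its restriction to $Y'$ is their connected sum, which determines both. Let $\fs'$ be the restriction to $Y'$ given by the pair $(\fs,\ft_1|_M)$. It is torsion. By (H3) there is an integer $\kappa$ such that
\[
t_{n,k}:=(\pi_k\otimes1)\Phi_Z(x_n)\in\cH_k(Y,\fs)\otimes\cH_j(Y',\fs'),\qquad j=2n+\kappa-k.
\]
This tensor is the whole component of $\Phi_X(\zeta_n)$ in $\cH_k(Y,\fs)\otimes\cH_j(Y',\fs')$. Indeed, a term $\Phi_Z\Phi_{X_0,\ft}(\zeta_n)$ with $\ft|_M\ne\ft_1|_M$ has no component in the pair $(\fs,\fs')$. A term with $\ft|_M=\ft_1|_M$ and $\ft\ne\ft_1$ has a different total degree in that pair, by Lemma \ref{ot}(2).

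Let $S_{n,k}\subset\cH_k(Y,\fs)$ be the space of slices of $t_{n,k}$. It remains to show that $S_{n,k}=\cH_k(Y,\fs)$ in the stated range. By (H2),
\[
(1\otimes U)t_{n+1,k}=t_{n,k}=(U\otimes1)t_{n+1,k+2}.
\]
Consequently
\begin{equation}\label{mono}
S_{n,k}\subset S_{n+1,k}\qquad\text{and}\qquad US_{n+1,k+2}=S_{n,k}.
\end{equation}

Choose $k_0$ such that $U:\cH_{k+2}(Y,\fs)\to\cH_k(Y,\fs)$ is bijective for $k\ge k_0$. For these $k$ we have $\cH_k(Y,\fs)\subset U^p\cH(Y)$ for every $p$. Proposition \ref{dual} shows that the increasing spaces $S_{n,k}$ exhaust $\cH_k(Y,\fs)$ as $n\to\infty$. This space is finite-dimensional. So there is $n_0\ge0$ with $S_{n,k}=\cH_k(Y,\fs)$ for $n\ge n_0$ and $k\in\{k_0,k_0+1\}$.

By the second identity in \eqref{mono} and the bijectivity of $U$, the same equality holds whenever $k\ge k_0$ and $2n-k\ge2n_0-k_0$. Take $j_0=2n_0-k_0+\kappa$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
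The lower estimate is Proposition \ref{lower}. By (H1) there are only finitely many classes below any given degree, so it suffices to prove the upper estimate for large $k$.

Let $X$ be as in Proposition \ref{cap}, with convex end $\partial B(a)$. Put
\[
V=\vol(Y,\lambda),\qquad V'=\vol(Y',\lambda'),\qquad v=v(X),
\]
so that $a^2=V+V'+v$. In what follows, $O(1)$ denotes quantities bounded independently of $k$ and $\sigma$.

Let $0\ne\sigma\in\cH_k(Y,\fs)$ and put $s=k/V$. Choose integers $n,l\ge0$ with
\[
|2n-s(V+V')|\le1,\qquad|2l-sv|\le1.
\]
Then $j=2n+\kappa-k=sV'+O(1)$. For large $k$ this is at least $\max(j_0,0)$, and Proposition \ref{cap} gives $\sigma=(\pi_k\otimes g)\Phi_X(\zeta_n)$.

By Proposition \ref{lower}, applied to $(Y',\lambda',\fs')$, every non-zero class in $\cH_j(Y',\fs')$ has spectral invariant at least $\sqrt{jV'}-O(1)$. Lemma \ref{slice} and (S1) therefore yield
\[
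c_\sigma(\lambda)+\sqrt{jV'}\le c_{\Phi_X(\zeta_n)}(\lambda\sqcup\lambda')+O(1).
\]
On the other hand, Proposition \ref{gain} with $\tau=\zeta_{n+l}$, together with (S4), gives
\[
c_{\Phi_X(\zeta_n)}(\lambda\sqcup\lambda')+\sqrt{2lv}\le a\sqrt{2(n+l)}+O(1).
\]
Up to bounded errors, the terms $\sqrt{jV'}$, $\sqrt{2lv}$ and $a\sqrt{2(n+l)}$ equal $\sqrt s\,V'$, $\sqrt s\,v$ and $\sqrt s\,a^2$. Adding the two inequalities, we conclude that
\[
c_\sigma(\lambda)\le\sqrt s\,(a^2-v-V')+O(1)=\sqrt s\,V+O(1)=\sqrt{kV}+O(1).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} {\sc G.~Beiner}, {\em Infinite ECH capacities and Anosov flows}, arXiv:2606.28316.

\bibitem{Bl} {\sc J.~M. Bloom}, {\em The combinatorics of Morse theory with boundary}, Proceedings of the G\"okova Geometry-Topology Conference 2012, Int. Press, 2013.

\bibitem{CHR} {\sc D.~Cristofaro-Gardiner, M.~Hutchings, and V.~G.~B. Ramos}, {\em The asymptotics of ECH capacities}, Invent. Math., 199 (2015), pp.~187--214.

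\bibitem{CS} {\sc D.~Cristofaro-Gardiner and N.~Savale}, {\em Sub-leading asymptotics of ECH capacities}, Selecta Math., 26 (2020).

\bibitem{DG} {\sc F.~Ding and H.~Geiges}, {\em A Legendrian surgery presentation of contact $3$-manifolds}, Math. Proc. Cambridge Philos. Soc., 136 (2004), pp.~583--598.

\bibitem{Ed} {\sc O.~Edtmair}, {\em Packing stability and the subleading asymptotics of symplectic Weyl laws}, arXiv preprint, 2025.

\bibitem{El} {\sc Y.~Eliashberg}, {\em Classification of overtwisted contact structures on $3$-manifolds}, Invent. Math., 98 (1989), pp.~623--637.

\bibitem{EM} {\sc Y.~Eliashberg and E.~Murphy}, {\em Making cobordisms symplectic}, J. Amer. Math. Soc., 36 (2023), pp.~1--29.

\bibitem{Ga} {\sc D.~T. Gay}, {\em Symplectic $2$-handles and transverse links}, Trans. Amer. Math. Soc., 354 (2002), pp.~1027--1047.

\bibitem{Hq} {\sc M.~Hutchings}, {\em Quantitative embedded contact homology}, J. Differential Geom., 88 (2011), pp.~231--266.

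\bibitem{Hr} {\sc M.~Hutchings}, {\em ECH capacities and the Ruelle invariant}, J. Fixed Point Theory Appl., 24 (2022).

\bibitem{He} {\sc M.~Hutchings}, {\em Elementary spectral invariants and quantitative closing lemmas for contact three-manifolds}, arXiv:2208.01767.

\bibitem{Hs} {\sc M.~Hutchings}, {\em Elementary spectral invariants and three-dimensional Reeb dynamics}, arXiv:2605.12958.

\bibitem{HT} {\sc M.~Hutchings and C.~H. Taubes}, {\em Proof of the Arnold chord conjecture in three dimensions, II}, Geom. Topol., 17 (2013), pp.~2601--2688.

\bibitem{KM} {\sc P.~B. Kronheimer and T.~S. Mrowka}, {\em Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem{KLT} {\sc \c{C}.~Kutluhan, Y.-J. Lee, and C.~H. Taubes}, {\em $HF=HM$, V: Seiberg--Witten Floer homology and handle additions}, Geom. Topol., 24 (2020), pp.~3471--3748.

\bibitem{Li} {\sc F.~Lin}, {\em $\mathrm{Pin}(2)$-monopole Floer homology, higher compositions and connected sums}, J. Topol., 10 (2017), pp.~921--969.

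\bibitem{Oz} {\sc B.~Ozbagci}, {\em A note on contact surgery diagrams}, Internat. J. Math., 16 (2005), pp.~87--99.

\bibitem{Su} {\sc W.~Sun}, {\em An estimate on energy of min-max Seiberg--Witten Floer generators}, Math. Res. Lett., 26 (2019).

\bibitem{Ta} {\sc C.~H. Taubes}, {\em Embedded contact homology and Seiberg--Witten Floer cohomology I--V}, Geom. Topol., 14 (2010), pp.~2497--3000.

\bibitem{We} {\sc A.~Weinstein}, {\em Contact surgery and symplectic handlebodies}, Hokkaido Math. J., 20 (1991), pp.~241--251.

\bibitem{Ze} {\sc K.~Zehmisch}, {\em Strong fillability and the Weinstein conjecture}, arXiv:math/0405203.

\bibitem{Zk} {\sc I.~Zemke}, {\em Duality and mapping tori in Heegaard Floer homology}, J. Topol., 14 (2021).

\end{thebibliography}
\end{document}
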